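\documentclass[reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz-cd,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{warn}[thm]{Warning}
\newtheorem{qst}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Glop}{\mathrm{Glo}^+}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\cCAlg}{\mathrm{cCAlg}}
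\newcommand{\Lax}{\mathrm{Lax}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ff}{{\varphi=1}}
\newcommand{\sslash}{/\!/}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Integral models for spaces via cofree coalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yuan showed that a simply connected finite complex is determined by its Spanier--Whitehead dual, regarded as an $\E_\infty$-ring with trivialized Frobenius. We remove the finiteness hypothesis and determine the essential image: the suspension spectrum gives an equivalence between simply connected spaces and simply connected Frobenius fixed $\E_\infty$-coalgebras. It is fully faithful on all nilpotent spaces, and from an arbitrary connected space it recovers the Bousfield--Kan integral completion.

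We prove the same statements for coalgebras with genuine equivariant comultiplications along all maps of finite groupoids. Dualizing, we prove Yuan's conjecture on extended global algebras and settle his question about the essential image. In both settings the main point is that $\Sigma^\infty_+\Omega^\infty E$ is cofree on $E$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Simply connected spaces have algebraic models rationally, by Quillen and Sullivan \cite{Quillen,Sullivan}, and at each prime, by Mandell \cite{Mandell}. The naive integral analog is false, since the $\E_\infty$-algebra of integral cochains has too many maps \cite{MandellZ}. Yuan repaired this by working over the sphere spectrum and keeping track of the Frobenius of Nikolaus and Scholze \cite{NS}. For each prime $p$, he constructed an action of $S^1$, with monodromy the Frobenius, on a category of perfect $p$-complete $\E_\infty$-rings. An $\E_\infty$-ring is \emph{Frobenius fixed} when each of its $p$-completions has been made a homotopy fixed point. Write $\CAlg^\ff$ for the $\infty$-category of these.

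\begin{thm}[Yuan {\cite[Theorem C]{Yuan}}]\label{thm:yuan}
The contravariant functor $X\mapsto \bS^X$ from simply connected finite complexes to $\CAlg^\ff$ is fully faithful.
\end{thm}

Three problems are raised in \cite[\S\S7.3--7.4]{Yuan}. The spaces are required to be finite. The essential image is not determined. Finally, it is conjectured that there is a second model, the \emph{extended global algebras}, in which the trivializations of Frobenius are encoded by equivariant multiplicative transfers. We address all three. For the first we pass from rings to coalgebras, because the ring of $p$-adic spherical cochains on $BC_p$ already lies outside the domain of Yuan's action.

\subsection{Summary of results}

We study two $\infty$-categories of coalgebras in spectra, both defined in \S\ref{sub:models}: the \emph{Frobenius fixed coalgebras} $\cCAlg^\ff$ and the \emph{extended global coalgebras} $\cCAlg^{\Glop}$. The suspension spectrum $\bS[X]=\Sigma^\infty_+X$ lifts to each. A coalgebra $C$ is \emph{simply connected} if the fiber of its counit $C\to\bS$ is $2$-connective. We write $\Z_\infty X$ for the Bousfield--Kan completion of $X$.

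\begin{thmA}[Frobenius Fixed Model]\leavevmode
\begin{enumerate}
\item For every connected space $X$ and every space $Y$, there is a natural equivalence
\[
\Map_{\cCAlg^\ff}(\bS[Y],\bS[X])\simeq \Map(Y,\Z_\infty X)
\]
under $\Map(Y,X)$. In particular, $\bS[-]$ is fully faithful on nilpotent spaces.
\item The functor $\bS[-]$ is an equivalence from the $\infty$-category of simply connected spaces to the $\infty$-category of simply connected Frobenius fixed coalgebras.
\end{enumerate}
\end{thmA}

\begin{thmB}[Extended Global Model]
Both parts of Theorem A hold with $\cCAlg^{\Glop}$ in place of $\cCAlg^\ff$.
\end{thmB}

There is no finiteness or finite type hypothesis in these theorems. Part (1) is sharp, in that it identifies exactly the connected spaces which the models recover: those for which $X\to\Z_\infty X$ is an equivalence. Returning to rings, we obtain the following.

\begin{thmC}[Finite Complexes]
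Let $\mathcal R$ be either $\CAlg^\ff$ or the $\infty$-category $\CAlg^{\Glop}$ of extended global algebras.
\begin{enumerate}
\item The contravariant functor $X\mapsto\bS^X\in\mathcal R$ is fully faithful on nilpotent finite complexes.
\item An object $A\in\mathcal R$ is equivalent to $\bS^X$ for a simply connected finite complex $X$ if and only if $A$ is a finite spectrum and, for every prime $p$, the unit $\F_p\to\F_p\otimes A$ is an isomorphism on $\pi_i$ for $i\geq-1$.
\end{enumerate}
\end{thmC}

For $\CAlg^{\Glop}$, part (1) contains the conjecture of \cite[\S7.4]{Yuan}. For $\CAlg^\ff$, part (2) settles the question of \cite[\S7.3]{Yuan}, with one correction.

\begin{warn}
That question imposes the condition on the unit only with $\Z$ coefficients. In this form the answer is negative. The ring $\bS^{\mathbb{RP}^2}$ satisfies the integral condition, because $H^1(\mathbb{RP}^2;\Z)=0$, but $H^1(\mathbb{RP}^2;\F_2)\neq0$. Theorem C says that the answer becomes positive once $\pi_{-2}(\Z\otimes A)$ is also required to be torsion free.
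\end{warn}

\subsection{The two models}\label{sub:models}

Let $\cCAlg$ denote the $\infty$-category of connective counital $\E_\infty$-coalgebras in spectra, and $\cCAlg_p$ its analog in $p$-complete spectra. For a bounded below $p$-complete spectrum $M$, the Tate diagonal $\Delta_M:M\to T_p(M):=(M^{\otimes p})^{tC_p}$ is an equivalence \cite[Theorem III.1.7]{NS}. The comultiplication of a coalgebra $C$ gives a map $\delta_C:C\to T_p(C)$, and the \emph{Frobenius} of $C$ is $\varphi_C=\Delta_C^{-1}\delta_C$.

\begin{thm}[Nikolaus {\cite[Theorem 1.3]{Nik}}]\label{thm:nik}
The natural transformation $\varphi$ refines to an action of the monoidal category $B\Z_{\geq0}$ on the $\infty$-category of bounded below $p$-complete $\E_\infty$-coalgebras.
\end{thm}

\begin{defn}
Let $\cCAlg_p^{\mathrm{perf}}\subset\cCAlg_p$ be the full subcategory on which $\varphi$ is an equivalence. There the action extends to $B\Z=S^1$, and we set
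\[
\cCAlg_p^\ff=(\cCAlg_p^{\mathrm{perf}})^{hS^1},\qquad
\cCAlg^\ff=\cCAlg\times_{\prod_p\cCAlg_p}\prod_p\cCAlg_p^\ff .
\]
\end{defn}

The second model involves no primes. Yuan's $(2,1)$-category $\Glop$ has finite groupoids as objects and finite bisets as morphisms. He constructs a functor $Y\mapsto\Sp_Y$ on $\Glop$ whose values are the $\infty$-categories of genuine equivariant spectra \cite[\S2]{Yuan}. The functors $\sigma_*:\Sp_X\to\Sp_Y$ are composites of restrictions, inflations, norms and geometric fixed points. The \emph{left morphisms} are those given by pullback along a map of groupoids. An extended global algebra is a section of the associated coCartesian fibration which is coCartesian over the left morphisms. We dualize this.

\begin{defn}
An \emph{extended global coalgebra} is a section, coCartesian over the left morphisms, of the coCartesian fibration classified by $Y\mapsto\Sp_Y^{\op}$. We let $\cCAlg^{\Glop}$ be the opposite of the $\infty$-category of such sections.
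\end{defn}

Such a coalgebra $C$ consists of objects $C(Y)\in\Sp_Y$ and coherent maps $C(Y)\to\sigma_*C(X)$. Each $C(Y)$ is the underlying spectrum $C(*)$ with trivial action. Informally, $C(*)$ has genuine equivariant comultiplications $C(*)\to N^GC(*)$ whose geometric fixed points are the identity.

\subsection{Cofree coalgebras}

Theorems A and B are deduced from a single assertion about each model.

\begin{thm}\label{thm:cofree}
Let $C$ be a Frobenius fixed coalgebra or an extended global coalgebra, and let $E$ be a $1$-connective spectrum. Composition with the counit $\epsilon:\bS[\Omega^\infty E]\to E$ gives an equivalence
\[
\Map(C,\bS[\Omega^\infty E])\xrightarrow{\ \sim\ }\Map_{\Sp}(C,E).
\]
\end{thm}

For Frobenius fixed coalgebras, we first prove a $p$-complete version using results of Bachmann--Burklund and Riedel. The difficulty in passing to the integers is that coalgebras have no evident arithmetic square, since completion does not commute with tensor products of infinite spectra. We construct the square among lax monoidal functors instead.

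For extended global coalgebras, we express the Goodwillie tower of $\Sigma^\infty_+\Omega^\infty$ as a limit of genuine fixed points of norms. This argument uses neither the Segal conjecture nor $p$-adic homotopy theory.

\subsection{Relationship to other work}

The program of modeling spaces by coalgebras with trivialized Frobenius is due to Nikolaus; see \cite[\S1.6]{Yuan}. Bachmann and Burklund \cite{BB} removed the finite type hypothesis from Mandell's theorem by using coalgebras over a separably closed field, and Riedel \cite{Riedel} lifted their embedding to the spherical Witt vectors. These results and Theorem \ref{thm:nik} are essential inputs to Theorem A. The $p$-complete embedding (Corollary \ref{cor:padic}) is announced as future work in \cite{Riedel}. In \cite{Nik}, Nikolaus announces joint work with Riedel on non-finite versions of the theorems of Yuan and Mandell, and reports unpublished work of Yuan on global coalgebras. We have not seen these works, and they may overlap with Theorem A.

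Integral models for nilpotent spaces of finite type, based on binomial or $\lambda$-rings, are given in \cite{Horel,KSZ,Antieau}. Antieau also gives a synthetic $p$-adic model in finite type, and Burklund and Subramanian \cite{BS} treat $p$-completions of nilpotent finite complexes over general coefficient rings.

Heuts \cite{Heuts}, extending Klein's metastable theory \cite{Klein}, identifies pointed simply connected spaces with \emph{Tate coalgebras}. These are defined inductively along a Goodwillie tower, and are the closest precedent for Theorem B. Blomquist and Harper \cite{BH} identify the same spaces with coalgebras over $\Sigma^\infty\Omega^\infty$. A close relation between Goodwillie towers and genuine equivariant spectra appears in Glasman's work \cite{Glasman}.

\subsection{Organization}

In \S\ref{sect:recog} we show that the conclusions of Theorem A follow from two axioms, one of which is Theorem \ref{thm:cofree}. We verify the axioms for Frobenius fixed coalgebras in \S\ref{sect:frob} and for extended global coalgebras in \S\ref{sect:glo}. In \S\ref{sect:finite} we prove Theorem C and describe the pointed connected objects of both models.

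\subsection{Notation and conventions}
\begin{itemize}
\item We write $R[X]=R\otimes\Sigma^\infty_+X$, and $\bS_p[X]$ for the $p$-completion of $\bS[X]$. Abelian groups are identified with Eilenberg--MacLane spectra.
\item A spectrum is $n$-connective if $\pi_i$ vanishes for $i<n$. It is \emph{complete} if $M\to\widehat M:=\prod_pM^\wedge_p$ is an equivalence.
\item Nilpotent spaces are connected.
\end{itemize}

\section{A recognition principle}\label{sect:recog}

In \S\ref{sub:stable} we single out some limits of spaces which both models will preserve. In \S\ref{sub:recog} we prove the recognition principle, and in \S\ref{sub:good} we record a fact about $\Sigma^\infty_+\Omega^\infty$ that is used for both models.

\subsection{Stable limits}\label{sub:stable}

\begin{rec}[\cite{BK}]\label{rec:BK}
Let $R$ be $\Z$ or $\F_p$, and let $RX$ be the fiber of $\Omega^\infty R[X]\to R$ over $1$. This is the monad of an adjunction whose left adjoint is $R[-]$, with values in $R$-modules over $R$. The resolution $X\to R^{\bullet+1}X$ therefore splits after applying $R[-]$. Its totalization is $R_\infty X$.

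If $X$ is connected, each $R^{n+1}X$ is equivalent to $\Omega^\infty E$ for a $1$-connective $R$-module $E$. If $X$ is nilpotent, then $X\simeq\Z_\infty X$, and $X\to(\F_p)_\infty X$ is the $\F_p$-homology localization.
\end{rec}

\begin{defn}
A cone of spaces $X\to(X_\alpha)$ is a \emph{stable limit} if, for every finite group $G$ and finite $G$-set $T$, the map $\bS[X^T]_{hG}\to\lim_\alpha\bS[X_\alpha^T]_{hG}$ is an equivalence.
\end{defn}

\begin{lem}\label{lem:stable}
The following are stable limits:
\begin{enumerate}
\item an augmented cosimplicial space $X\to X^\bullet$ which splits after applying $\Z[-]$;
\item the cobar construction $X\times_BY\to X\times B^\bullet\times Y$, when $B$ is simply connected;
\item the limit of a tower whose transition maps have connectivity tending to infinity.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For an abelian group $A$, the spectrum $A[X^T]_{hG}=A\otimes_\Z(\Z[X]^{\otimes T})_{hG}$ is a functor of the module $\Z[X]$. The cone is thus a limit with $A$ coefficients, hence with $\tau_{\leq j}\bS$ coefficients. Now take the limit over $j$.

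(2) The $T$-th power of the cone is the cobar construction over the simply connected space $B^T$. After applying $\bS[-]$, the $s$-th layer of its Tot tower is
\[
\Sigma^{-s}\,\bS[X^T]\otimes\fib(\bS[B^T]\to\bS)^{\otimes s}\otimes\bS[Y^T],
\]
which is $s$-connective. So the totalization is connective, and it commutes with homotopy orbits and with $\Z\otimes-$. The claim reduces to the Eilenberg--Moore theorem \cite{EM}.

(3) Finite powers, $\bS[-]$ and homotopy orbits preserve the connectivity of maps.
\end{proof}

\subsection{The recognition theorem}\label{sub:recog}

Let $\D$ be an $\infty$-category with small colimits and a terminal object $\bS$. Let $U:\D\to\Sp$ be a conservative, colimit preserving functor which takes $\bS$ to the sphere spectrum. Then $X\mapsto\colim_X\bS$ lifts $\bS[-]$ to $\D$. Consider the following axioms.
\begin{itemize}
\item[(L)] The functor $\bS[-]$ takes stable limits to limits in $\D$.
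\item[(F)] For all $C\in\D$ and all $1$-connective $E$, the map $\Map_\D(C,\bS[\Omega^\infty E])\to\Map_{\Sp}(UC,E)$ given by $f\mapsto\epsilon\circ Uf$ is an equivalence.
\end{itemize}

\begin{thm}\label{thm:recog}
If (L) and (F) hold, then both parts of Theorem A hold for $\D$.
\end{thm}

Part (2) is proved by a Postnikov induction, as in the characterization theorems of \cite{Mandell,BB}.

\begin{proof}
For $C\in\D$, put $H_C(X)=\Map_\D(C,\bS[X])$.

(1) Both sides take colimits in $Y$ to limits, so we may assume $Y=*$. By (F), the natural map $X\to H_\bS(X)$ is an equivalence when $X=\Omega^\infty E$ with $E$ $1$-connective. For connected $X$, axiom (L) and Lemma \ref{lem:stable}(1) then give
\[
H_\bS(X)\simeq\Tot H_\bS(\Z^{\bullet+1}X)\simeq\Tot\Z^{\bullet+1}X=\Z_\infty X.
\]

(2) It remains to prove essential surjectivity. By (F), $H_C$ preserves finite products of spaces of the form $\Omega^\infty E$. For connected $X$ and $Y$, the product of their resolutions is a stable limit by Lemma \ref{lem:stable}(1), so $H_C$ preserves $X\times Y$. By Lemma \ref{lem:stable}(2), $H_C$ also preserves pullbacks of connected spaces over a simply connected base.

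Let $C$ be simply connected. We construct a tower of simply connected spaces $X_n$, for $n\geq2$, and compatible maps $f_n:C\to\bS[X_n]$ such that $Q_n=\cofib(Uf_n)$ is $(n+1)$-connective. Begin with $X_2=*$.

Given $f_n$, put $\pi=\pi_{n+1}Q_n$. The composite $\kappa:\bS[X_n]\to Q_n\to\Sigma^{n+1}\pi$ is adjoint to a map $k:X_n\to K(\pi,n+1)$. Let $X_{n+1}$ be the fiber of $k$, which is simply connected. By (F), the canonical nullhomotopy of $\kappa\circ Uf_n$ gives a path from $\bS[k]\circ f_n$ to the base point of $H_C(K(\pi,n+1))$. Since $H_C$ preserves the fiber of $k$, this path defines a lift $f_{n+1}$ of $f_n$.

Let $Q'=\cofib(\bS[X_{n+1}]\to\bS[X_n])$. There is a cofiber sequence $Q_{n+1}\to Q_n\to Q'$. The tautological nullhomotopy of $k$ on $X_{n+1}$ gives a map $Q'\to\Sigma^{n+1}\pi$, and by the choice of $f_{n+1}$ its composite with $Q_n\to Q'$ is the truncation map. The relative Serre spectral sequence has the form
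\[
H_s\big(X_n;\widetilde H_{t-1}(K(\pi,n))\big)\Longrightarrow H_{s+t}(Q').
\]
We have $H_1(X_n)=0$, and $H_{n+1}(K(\pi,n))=0$ because $n\geq2$. It follows that $Q'$ is $(n+1)$-connective, that $H_{n+1}(Q')\to\pi$ is an isomorphism, and that $H_{n+2}(Q')=0$. The long exact sequence gives $H_i(Q_{n+1})=0$ for $i\leq n+1$. Since $Q_{n+1}$ is bounded below, it is $(n+2)$-connective.

The space $X=\lim X_n$ is simply connected. By Lemma \ref{lem:stable}(3), the $f_n$ assemble to a map $f:C\to\bS[X]$. The cofiber of $Uf$ is $n$-connective for every $n$, so $f$ is an equivalence.
\end{proof}

\subsection{The Goodwillie tower}\label{sub:good}

The functor $E\mapsto\bS[\Omega^\infty E]$ has $m$-th Goodwillie layer $(E^{\otimes m})_{h\Sigma_m}$, and its tower converges when $E$ is $1$-connective \cite{AK}. The diagonal and the counit give natural maps
\[
\gamma_m:\bS[\Omega^\infty E]\to(\bS[\Omega^\infty E]^{\otimes m})^{h\Sigma_m}\to(E^{\otimes m})^{h\Sigma_m},
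\]
whose targets are $m$-excisive in $E$.

\begin{lem}\label{lem:layer}
Both $\gamma_m$ and the norm map $(E^{\otimes m})_{h\Sigma_m}\to(E^{\otimes m})^{h\Sigma_m}$ induce equivalences on $m$-th Goodwillie layers.
\end{lem}

\begin{proof}
The case $m=0$ is clear. For $m\geq1$, it suffices to check this on multilinearized $m$-th cross effects \cite{Goodwillie}. On cross effects, the norm induces the identity of $E_1\otimes\dots\otimes E_m$. The map $\gamma_m$ induces the tensor product of the counits $\Sigma^\infty\Omega^\infty E_i\to E_i$, and these counits become equivalences on linearization.
\end{proof}

\begin{cor}\label{cor:complete}
If $E$ is $1$-connective, the fiber of $(\gamma_m)_m:\bS[\Omega^\infty E]\to\prod_{m\geq0}(E^{\otimes m})^{h\Sigma_m}$ is complete.
\end{cor}

\begin{proof}
The map is the limit of a map of towers $P_m\bS[\Omega^\infty E]\to\prod_{j\leq m}(E^{\otimes j})^{h\Sigma_j}$. On the $m$-th fibers of these towers, we have a map from an $m$-homogeneous functor to $(E^{\otimes m})^{h\Sigma_m}$. By Lemma \ref{lem:layer} it is the inclusion of the top layer, and so is the norm. Its cofiber is therefore $(E^{\otimes m})^{t\Sigma_m}$.

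Complete spectra are closed under shifts, extensions and limits, so it suffices to see that $M^{t\Sigma_m}$ is complete for bounded below $M$. Now $M^{t\Sigma_m}\simeq\lim_j(\tau_{\leq j}M)^{t\Sigma_m}$ by \cite[Lemma I.2.6]{NS}. When $M$ is an Eilenberg--MacLane spectrum, the homotopy groups of $M^{t\Sigma_m}$ are killed by $m!$.
\end{proof}

\section{Frobenius fixed coalgebras}\label{sect:frob}

This section proves Theorem A. We verify (L) in \S\ref{sub:lax}, a $p$-complete form of (F) in \S\ref{sub:padic}, and (F) itself in \S\ref{sub:arith}.

Colimits of coalgebras are computed on underlying objects, and the unit is terminal. The subcategory $\cCAlg_p^{\mathrm{perf}}$ contains the unit, and it is closed under colimits because $\varphi$ is natural. So $\cCAlg_p^\ff$ and $\cCAlg^\ff$ have colimits and terminal objects, which the forgetful functors preserve. In particular, $\cCAlg^\ff$ fits the setting of \S\ref{sub:recog}.

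For $C,D\in\cCAlg_p^\ff$, the circle acts on $\Map_{\cCAlg_p}(C,D)$, and
\begin{equation}\label{eq:fixed}
\Map_{\cCAlg_p^\ff}(C,D)\simeq\Map_{\cCAlg_p}(C,D)^{hS^1}.
\end{equation}
The fixed point structures include homotopies $\varphi_C\simeq\id$ and $\varphi_D\simeq\id$. For a suitable orientation of $S^1$, the orbit of a map $f$ is the loop
\begin{equation}\label{eq:orbit}
f\simeq f\varphi_C\simeq\varphi_Df\simeq f.
\end{equation}

\subsection{Coalgebras as lax monoidal functors}\label{sub:lax}

Give $\Fin$ the monoidal structure of disjoint union. A coalgebra $C$ in a symmetric monoidal $\infty$-category $\mathcal C$ is the same as a symmetric monoidal functor $C^\otimes:\Fin^\op\to\mathcal C$, $I\mapsto C^{\otimes I}$ \cite[\S2.2.4]{HA}. Thus coalgebras form a full subcategory of the $\infty$-category $\Lax(\mathcal C)$ of lax symmetric monoidal functors $\Fin^\op\to\mathcal C$. Limits in $\Lax(\mathcal C)$ are computed pointwise \cite[\S3.2.2]{HA}.

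\begin{lem}\label{lem:Lfrob}
The $\infty$-category $\cCAlg^\ff$ satisfies (L). Moreover, $\bS_p[-]$ takes a cone $X\to(X_\alpha)$ to a limit in $\cCAlg_p^\ff$ in either of the following cases:
\begin{enumerate}
\item the cone is a stable limit;
\item $\F_p[X^I]\to\lim_\alpha\F_p[X_\alpha^I]$ is an equivalence for every finite set $I$.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases $\bS_p[X^I]\to\lim_\alpha\bS_p[X_\alpha^I]$ is an equivalence for all $I$. In case (1), this is because $p$-completion preserves limits. In case (2), it can be checked modulo $p$, where it holds because each $\tau_{\leq j}(\bS/p)$ is a finite extension of shifts of $\F_p$. Hence the cone is a limit in $\cCAlg_p$, and by \eqref{eq:fixed} also in $\cCAlg_p^\ff$.

A stable limit likewise gives a limit in $\cCAlg$. Axiom (L) follows from the definition of $\cCAlg^\ff$ as a pullback.
\end{proof}

\subsection{Cofreeness at a prime}\label{sub:padic}

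Put $k=\F_p$. For a $k$-module $M$, put $T_k(M)=(M^{\otimes_kp})^{tC_p}$. We use two results from the literature. The first is the Artin--Schreier pullback square of \cite{BB}, written in terms of mapping spaces.

\begin{thm}[Bachmann--Burklund \cite{BB}]\label{thm:BB}
Let $W$ range over finite dimensional pointed spaces, and put $M=k\otimes\Sigma^\infty W$. There is a natural $k$-linear map $\mathrm{pr}:T_k(M)\to M$, sending $1$ to $1$ when $W=S^0$, with the following properties. For a $k$-coalgebra $D$ and a $k$-linear map $g:D\to M$, let $F(g)$ be the composite
\[
D\to T_k(D)\xrightarrow{T_k(g)}T_k(M)\xrightarrow{\mathrm{pr}}M.
\]
Then the counit $\epsilon:k[\Omega^\infty M]\to M$ admits a homotopy $F(\epsilon)\simeq\epsilon$, natural in $W$. If $W$ is a wedge of $n$-spheres, this homotopy identifies the space of coalgebra maps $D\to k[\Omega^\infty M]$ with the equalizer of $F$ and the identity on $\Map_k(D,M)$.
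\end{thm}

\begin{thm}[Riedel {\cite[Theorem A]{Riedel}}]\label{thm:Riedel}
For a connected space $X$ and $C\in\cCAlg_p$, base change identifies $\Map_{\cCAlg_p}(C,\bS_p[X])$ with the space of $k$-coalgebra maps $k\otimes C\to k[X]$.
\end{thm}

\begin{prop}\label{prop:padic}
For $C\in\cCAlg_p^\ff$ and $E$ a $1$-connective spectrum, the counit induces an equivalence
\[
\Map_{\cCAlg_p^\ff}(C,\bS_p[\Omega^\infty E])\xrightarrow{\ \sim\ }\Map_{\Sp}(C,E^\wedge_p).
\]
\end{prop}

\begin{proof}
\emph{Step 1: comparison of Frobenius maps.} Let $M=k\otimes\Sigma^\infty W$ be as in Theorem \ref{thm:BB}. The functors $W\mapsto M$ and $W\mapsto\Omega^\infty M$ are reduced, excisive, and left Kan extended from finite complexes. So each has the discrete space of natural endomorphisms $\Map_{\Sp}(k,k)\simeq\F_p$. (This observation is used in the same way in \cite[\S3]{BB}.) In particular, the composite
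\[
M\xrightarrow{\Delta_M}T_p(M)\to T_k(M)\xrightarrow{\mathrm{pr}}M
\]
is naturally the identity, since it fixes $1$ when $W=S^0$.

For any $C\in\cCAlg_p$ and any map of spectra $g:C\to M$, we have $T_p(g)\delta_C\simeq\Delta_Mg\varphi_C$. Thus, under the identification $\Map_k(k\otimes C,M)\simeq\Map_{\Sp}(C,M)$, we have $F(g)\simeq g\varphi_C$, naturally in $C$ and $W$.

Put $D=\bS_p[\Omega^\infty M]$. We now have two homotopies $\epsilon\varphi_D\simeq\epsilon$, both natural in $W$. One comes from Theorem \ref{thm:BB}, and the other from the fixed point structure on $D$. They agree, because the space of natural maps $D\to M$ is the space of natural endomorphisms of $\Omega^\infty M$, which is discrete.

\emph{Step 2: Eilenberg--MacLane spectra.} Let $E=M=\Sigma^nV$, with $V$ an $\F_p$-vector space and $n\geq1$. By Step 1 and Theorems \ref{thm:BB} and \ref{thm:Riedel}, the map
\[
f\longmapsto\big(\epsilon f,\ \epsilon f\varphi_C\simeq\epsilon\varphi_Df\simeq\epsilon f\big)
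\]
is an equivalence from $\Map_{\cCAlg_p}(C,D)$ to the equalizer of $\varphi_C^*$ and the identity on $\Map_{\Sp}(C,M)$.

The homotopy $\varphi_C\simeq\id$ identifies this equalizer with $\Map(S^1,\Map_{\Sp}(C,M))$. The equivalence then sends $f$ to $\epsilon$ applied to the orbit \eqref{eq:orbit}. In other words, it is the $S^1$-equivariant map to the coinduced $S^1$-space which is adjoint to $f\mapsto\epsilon f$. Taking homotopy fixed points and using \eqref{eq:fixed} proves the proposition for $E$.

\emph{Step 3: bounded torsion spectra.} The tensor product of coalgebras is their product, so $\bS_p[-]$ preserves finite products. By Lemmas \ref{lem:stable}(2) and \ref{lem:Lfrob}, it preserves pullbacks over simply connected spaces. So if the proposition holds for $E$, it holds for the fiber of any map $E\to\Sigma^{n+1}V$ with $n\geq1$. By induction it holds for every $1$-connective $E$ with finitely many nonzero homotopy groups, each killed by a power of $p$.

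\emph{Step 4: the general case.} Step 3 applies to $E_j=\tau_{\leq j}(E/p^j)$, and $E^\wedge_p\simeq\lim_jE_j$. It therefore suffices to check condition (2) of Lemma \ref{lem:Lfrob} for the cone $\Omega^\infty E\to(\Omega^\infty E_j)$. Replacing $E$ by $E^I$, we may take $I$ to be a point. The truncations do not affect the limit.

The fibers of the principal fibrations $\Omega^\infty E\to\Omega^\infty(E/p^j)$ form the tower $\cdots\xrightarrow{p}\Omega^\infty E\xrightarrow{p}\Omega^\infty E$. On the connected bicommutative Hopf algebra $H_*(\Omega^\infty E;\F_p)$, multiplication by $p^r$ factors through the $r$-fold Verschiebung. It therefore vanishes in degrees $0<t<p^r$. The Serre spectral sequence now shows that
\[
H_i(\Omega^\infty E;\F_p)\to\{H_i(\Omega^\infty(E/p^j);\F_p)\}_j
\]
is a pro-isomorphism for each $i$, which gives the required equivalence.
\end{proof}

\begin{cor}\label{cor:padic}
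For connected $X$ and any $Y$, we have $\Map_{\cCAlg_p^\ff}(\bS_p[Y],\bS_p[X])\simeq\Map(Y,(\F_p)_\infty X)$ under $\Map(Y,X)$.
\end{cor}

\begin{proof}
The resolution $X\to\F_p^{\bullet+1}X$ satisfies condition (2) of Lemma \ref{lem:Lfrob}, since it splits after applying $\F_p[-]$. Now argue as in Theorem \ref{thm:recog}(1), using Proposition \ref{prop:padic}.
\end{proof}

\subsection{An arithmetic square}\label{sub:arith}

The following statement involves no Frobenius.

\begin{prop}\label{prop:square}
For $C\in\cCAlg$ and $E$ a $1$-connective spectrum, the following square is Cartesian:
\[
\begin{tikzcd}
\Map_{\cCAlg}(C,\bS[\Omega^\infty E])\arrow[r]\arrow[d]&\prod_p\Map_{\cCAlg_p}(C^\wedge_p,\bS_p[\Omega^\infty E])\arrow[d]\\
\Map_{\Sp}(C,E)\arrow[r]&\prod_p\Map_{\Sp}(C,E^\wedge_p).
\end{tikzcd}
\]
\end{prop}

\begin{proof}
The $\infty$-category $\Lax(\Sp)$ consists of the commutative algebras for Day convolution on $\Fun(\Fin^\op,\Sp)$ \cite[\S2.2.6]{HA}. The Day convolution of $A$ and $A'$, evaluated at $K$, is a colimit over maps $K\to I\sqcup J$. The components of this index category correspond to decompositions $K=K_1\sqcup K_2$, and each has the terminal object $(K_1,K_2)$. So the value is $\bigoplus A(K_1)\otimes A'(K_2)$. The unit is $\bS$ placed at $\emptyset$.

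It follows that the restriction $\rho:\Fun(\Fin^\op,\Sp)\to\Fun(\Fin^\simeq,\Sp)$ to symmetric sequences is symmetric monoidal. Its right adjoint
\[
(RM)(I)=\prod_{m\geq0}\Big(\prod_{I^m}M(m)\Big)^{h\Sigma_m}
\]
is therefore lax symmetric monoidal, and $\rho\dashv R$ lifts to commutative algebras. For a spectrum $M$, the sequence $M^\otimes=(M^{\otimes m})_m$ is the free commutative algebra on $M$ placed in arity one. Hence, for every commutative algebra $N$ in symmetric sequences,
\begin{equation}\label{eq:R}
\Map_{\Lax(\Sp)}(C^\otimes,RN)\simeq\Map_{\Sp}(C,N(1)).
\end{equation}

Let $A=\bS[\Omega^\infty E]^\otimes\in\Lax(\Sp)$. The counit gives a map $\rho A\to E^\otimes$. Completion is lax symmetric monoidal, so by adjunction we obtain a square in $\Lax(\Sp)$:
\[
\begin{tikzcd}
A\arrow[r]\arrow[d]&\widehat A\arrow[d]\\
R(E^\otimes)\arrow[r]&R(\widehat{E^\otimes}).
\end{tikzcd}
\]
At a finite set $I$, the left map is the map of Corollary \ref{cor:complete} for the spectrum $E^I$. Since completion preserves limits, the right map is its completion. The fiber of the left map is complete, so the square is Cartesian.

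Now map $C^\otimes$ into this square. The bottom row is computed by \eqref{eq:R}. The top right corner is computed by the symmetric monoidal adjunctions between spectra and $p$-complete spectra. The result is the square in the statement.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $C\in\cCAlg^\ff$. By definition, $\Map_{\cCAlg^\ff}(C,\bS[\Omega^\infty E])$ is the pullback of the top row of Proposition \ref{prop:square} along the forgetful map from $\prod_p\Map_{\cCAlg_p^\ff}(C^\wedge_p,\bS_p[\Omega^\infty E])$. By that proposition, it is also the pullback of the bottom row along
\[
\prod_p\Map_{\cCAlg_p^\ff}(C^\wedge_p,\bS_p[\Omega^\infty E])\to\prod_p\Map_{\Sp}(C,E^\wedge_p).
\]
This map is an equivalence by Proposition \ref{prop:padic}, which proves (F). Axiom (L) is Lemma \ref{lem:Lfrob}, so Theorem \ref{thm:recog} applies.
\end{proof}

\section{Extended global coalgebras}\label{sect:glo}

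This section proves Theorem B. After fixing notation in \S\ref{sub:bisets}, we give a formula for maps into $\bS[Z]$ in \S\ref{sub:formula}, which implies (L). In \S\ref{sub:inert} we compute certain limits of genuine fixed points, and in \S\ref{sub:cofreeglo} we use them to prove (F).

\subsection{Bisets and inert morphisms}\label{sub:bisets}

A morphism $\sigma:X\to Y$ of $\Glop$ is a finite $(Y,X)$-biset $T$. Equivalently, it is the functor
\[
\sigma_!=T\times_X-:\Fin_X\to\Fin_Y,
\]
which may be any functor preserving finite colimits. We regard $\Fin_\bullet$ as a functor on $\Glop$ in this way.

The functor $\Sp_\bullet$ is built in \cite[\S2.2]{Yuan} from the functors $\Hom_X(T,-)$ on finite $X$-sets, by adjoining base points and sifted colimits and inverting spheres. In particular, the $\sigma_*$ are coherently symmetric monoidal and preserve sifted colimits, and $\Sigma^\infty_+$ carries $\Hom_X(T,-)$ to $\sigma_*$. A morphism $*\to Y$ is a finite $Y$-set $S$. We write $N^S:\Sp\to\Sp_Y$ for the associated functor, which is the indexed tensor power.

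Let $S\sslash Y$ denote the action groupoid, so that $\Fin_{S\sslash Y}=(\Fin_Y)_{/S}$. The forgetful functor is a morphism $S\sslash Y\to Y$ of $\Glop$, and
\begin{equation}\label{eq:lift}
\{\text{lifts of }\sigma:X\to Y\text{ to }S\sslash Y\}\simeq\Hom_{\Fin_Y}(\sigma_!(*),S).
\end{equation}

Call $\sigma$ \emph{inert} if $\sigma_!(*)=*$. Let $\I$ be the $(2,1)$-category of connected finite groupoids and inert morphisms. We write $G$ for its object $BG$, and $W_GH$ for the Weyl group of $H\subset G$.

A morphism $\sigma:G\to G'$ of $\I$ is a biset $T$ on which $G$ acts transitively. If $T\cong H\backslash G$, then $G'$ acts through a homomorphism $G'\to W_GH$. In this case $\sigma_!S=S/H$, and $\sigma_*M$ is the pullback of the genuine $W_GH$-spectrum $\Phi^HM$ along that homomorphism. In particular, $\sigma_*$ preserves all colimits. We call $\sigma$ \emph{free} if $H=1$.

The trivial group is initial in $\I$, and the morphisms out of it are left morphisms. Their functors $\Sp\to\Sp_G$ have right adjoints $M\mapsto M^G$. These assemble to a functor on the total category of $\Sp_\bullet$ over $\I$, with transition maps $M^G\to(\sigma_*M)^{G'}$. For an extended global coalgebra $C$, with $UC=C(*)$, we have
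\begin{equation}\label{eq:triv}
\Map(C(G),M)\simeq\Map(UC,M^G)
\end{equation}
naturally on this total category.

Colimits in $\cCAlg^{\Glop}$ are computed pointwise, since pullback functors preserve colimits, and $U$ is conservative. The unit section $Y\mapsto\bS_Y$ is coCartesian. It is terminal in $\cCAlg^{\Glop}$, because $\emptyset$ is initial in $\Glop$ and $\Sp_\emptyset=*$. So we are in the setting of \S\ref{sub:recog}.

\subsection{Maps into a suspension spectrum}\label{sub:formula}

\begin{cnstr}
For a space $Z$ and $S\in\Fin_Y$, let $Z^S$ be the genuine $Y$-space of maps $S\to Z$. For $Y=BG$, its $H$-fixed points are $Z^{S/H}$.

When $Z$ is a finite set, the bijections $\Hom_X(T,Z^S)\cong Z^{T\times_XS}$ make $S\mapsto\Sigma^\infty_+Z^S$ a natural transformation $\Fin_\bullet^\op\to\Sp_\bullet$. We extend this to all spaces $Z$ by sifted colimits. By naturality, $\Sigma^\infty_+Z^S\simeq N^S\bS[Z]$.

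The values at $S=*$, with the maps induced by $\sigma_!(*)\to*$, form an extended global coalgebra. It depends on $Z$ in a colimit preserving way and is terminal for $Z=*$, so it is $\bS[Z]$.
\end{cnstr}

Let $\K\to\Glop$ be the coCartesian fibration classified by $\Fin_\bullet^\op$. A morphism $(Y,S)\to(Y',S')$ in $\K$ consists of $\sigma:Y\to Y'$ and a map $S'\to\sigma_!S$. An extended global coalgebra $C$ determines a functor $h_Z$ from $\K$ to spaces,
\[
h_Z(Y,S)=\Map_{\Sp_Y}(C(Y),\Sigma^\infty_+Z^S).
\]
A morphism acts by applying $\sigma_*$, and then composing with $C(Y')\to\sigma_*C(Y)$ and with $Z^{\sigma_!S}\to Z^{S'}$.

\begin{lem}\label{lem:formula}
There is a natural equivalence $\Map(C,\bS[Z])\simeq\lim_\K h_Z$.
\end{lem}

\begin{proof}
By the end formula for natural transformations \cite[Proposition 5.1]{GHN}, the left side is the limit over the twisted arrow category of $\Glop$ of
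\[
(\sigma:X\to Y)\longmapsto\Map\big(C(Y),\sigma_*(\bS[Z](X))\big)=h_Z(Y,\sigma_!(*)).
\]
We must show that the functor $\ell:\sigma\mapsto(Y,\sigma_!(*))$ to $\K$ is coinitial.

It is a map of coCartesian fibrations over $\Glop$. On the fibers over $Y$, it is the opposite of $\Glop_{/Y}\to\Fin_Y$. By \eqref{eq:lift}, the latter has the fully faithful right adjoint $S\mapsto S\sslash Y$. So $\ell$ is a localization on each fiber, and in particular is coinitial on each fiber.

The comma category $\ell\downarrow(Y,S)$ is coCartesian over $\Glop_{/Y}$, which has a terminal object. It therefore has the weak homotopy type of its fiber over that object. This fiber is the corresponding comma category for $\ell$ over $Y$, which is weakly contractible.
\end{proof}

\begin{cor}\label{cor:Lglo}
The $\infty$-category $\cCAlg^{\Glop}$ satisfies (L).
\end{cor}

\begin{proof}
By Lemma \ref{lem:formula}, it suffices to see that $Z\mapsto\Sigma^\infty_+Z^S$ takes stable limits to limits in $\Sp_Y$. This can be checked on genuine fixed points. There it follows from the tom Dieck splitting \cite{LMS},
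\[
(\Sigma^\infty_+Z^S)^G\simeq\bigoplus_{(H)}\bS[Z^{S/H}]_{hW_GH}.\qedhere
\]
\end{proof}

\subsection{Limits over inert morphisms}\label{sub:inert}

Fix a finite group $G$ and a finite $G$-set $S$.

\begin{defn}
Let $\J(G,S)$ be the category of pairs
\[
(\sigma:G\to G'\text{ in }\I,\quad S'\to\sigma_!S\text{ in }\Fin_{G'}).
\]
A morphism $(\sigma,S')\to(\sigma',S'')$ is a morphism $\tau$ of $\I$ together with compatible identifications $\tau\sigma\cong\sigma'$ and $\tau_!S'\cong S''$. Thus $\J(G,S)\to\I$ is a left fibration, and $\J(G,\emptyset)=\I_{G/}$.

A \emph{figure} is a pair $x=(T,\,S'\to T\times_GS)$, where $T$ is a transitive right $G$-set and $S'$ is a finite set. Its \emph{size} is $|T|+|S'|$.
\end{defn}

An object of $\J(G,S)$ is the same as a finite group acting on a figure. A morphism $\tau$ with biset $K\backslash G'$ replaces the underlying figure $x$ by $x/K$. So morphisms never increase size, and they preserve size only when $K$ acts trivially on $x$.

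For a finite group $\Gamma$ and a functor $P:\I_{\Gamma/}\to\Sp$, put
\[
\Lambda(P)=\fib\Big(P(\id_\Gamma)\to\lim_{\tau\text{ not free}}P(\tau)\Big).
\]

\begin{lem}\label{lem:strata}
Let $\J=\J(G,S)$ and $P:\J\to\Sp$, and let $\J_{\leq m}$ be the full subcategory of objects of size at most $m$. Then $\lim_\J P$ is the limit of the tower $\lim_{\J_{\leq m}}P$, whose $m$-th layer is $\prod_x\Lambda(P_x)$. Here $x$ ranges over the finitely many isomorphism classes of figures of size $m$, and $P_x$ is the restriction of $P$ to $\J_{(\Aut(x),x)/}\simeq\I_{\Aut(x)/}$.
\end{lem}

\begin{proof}
On $\J_{\leq m}$, let $P'$ be the fiber of the map from $P$ to the right Kan extension of $P|_{\J_{\leq m-1}}$. The $m$-th layer is $\lim P'$. The functor $P'$ vanishes on $\J_{\leq m-1}$, and there are no morphisms from $\J_{\leq m-1}$ to the full subcategory $\J_m$ of objects of size $m$. So $P'$ is right Kan extended from $\J_m$.

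The category $\J_m$ is a disjoint union indexed by isomorphism classes of figures $x$. We claim that $(\Gamma,x)$, with $\Gamma=\Aut(x)$, is initial in its summand. Since $\Gamma$ acts faithfully on $T\sqcup S'$, a morphism out of $(\Gamma,x)$ preserves size exactly when it is free. For a free biset $V$, an identification $V\times_\Gamma x\cong x'$ is the same as an equivariant bijection $V\cong\mathrm{Iso}(x,x')$. This proves the claim. It also shows that $P'(\Gamma,x)=\Lambda(P_x)$.
\end{proof}

\begin{rec}[cf.\ \cite{LMS}]\label{rec:isotropy}
Say that $M\in\Sp_G$ is \emph{concentrated at $H$} if $\Phi^KM=0$ for all $K$ not conjugate to $H$. Every $G$-spectrum is a finite extension of such spectra. If its underlying spectrum vanishes, only subgroups $H\neq1$ are needed.

The spectra concentrated at $H$ form the localizing subcategory generated by
\[
M_H=\Coind_H^G\Sigma^\infty\widetilde E\mathcal P_H,
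\]
where $\mathcal P_H$ is the family of proper subgroups of $H$. We have $\Phi^HM_H\simeq\Coind_1^{W_GH}\bS$. If $M$ is concentrated at $H$, then
\begin{equation}\label{eq:conc}
M^G\xrightarrow{\ \sim\ }(\Phi^HM)^{W_GH}.
\end{equation}
Indeed, both sides preserve colimits, and for $M=M_H$ the counit of coinduction identifies both with $\bS$.
\end{rec}

\begin{lem}\label{lem:orbits}
For $M\in\Sp_\Gamma$, define $P_M:\I_{\Gamma/}\to\Sp$ by $P_M(\tau:\Gamma\to G')=(\tau_*M)^{G'}$. Then the maps
\[
\Lambda(P_M)\longleftarrow\Lambda(P_{E\Gamma_+\otimes M})\longrightarrow(E\Gamma_+\otimes M)^\Gamma\simeq M_{h\Gamma}
\]
are equivalences.
\end{lem}

\begin{proof}
The right map is an equivalence because $\tau_*(E\Gamma_+\otimes M)=0$ when $\tau$ is not free. For the left map we use induction on $|\Gamma|$. Since $\Lambda(P_M)$ is exact in $M$, it suffices to show that it vanishes when $M$ is concentrated at some $H\neq1$.

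The morphisms which are not free form the category $\J(\Gamma,\emptyset)_{\leq|\Gamma|-1}$. Its figures are the $\Gamma$-sets $K\backslash\Gamma$ with $K\neq1$, and their automorphism groups $W_\Gamma K$ are smaller than $\Gamma$. By Lemma \ref{lem:strata} and induction, the limit of $P_M$ over this category has layers $(\Phi^KM)_{hW_\Gamma K}$. Only the one with $K=H$ can be nonzero.

The $W_\Gamma H$-spectrum $\Phi^HM$ is concentrated at the trivial subgroup, so this layer is $(\Phi^HM)^{W_\Gamma H}$. Thus evaluation at $(W_\Gamma H,H\backslash\Gamma)$ identifies the limit with $(\Phi^HM)^{W_\Gamma H}$. By \eqref{eq:conc}, the map from $M^\Gamma$ to the limit is an equivalence.
\end{proof}

\subsection{Cofreeness}\label{sub:cofreeglo}

Let $E$ be a spectrum and $Z=\Omega^\infty E$. Each object $(\sigma,S'\to\sigma_!S)$ of $\J(G,S)$ gives a map
\[
\sigma_*\Sigma^\infty_+Z^S\simeq\Sigma^\infty_+Z^{\sigma_!S}\to\Sigma^\infty_+Z^{S'}\simeq N^{S'}\bS[Z]\xrightarrow{N^{S'}\epsilon}N^{S'}E.
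\]

\begin{prop}\label{prop:key}
If $E$ is $1$-connective, these maps induce an equivalence
\[
(\Sigma^\infty_+Z^S)^G\xrightarrow{\ \sim\ }\lim_{\J(G,S)}(N^{S'}E)^{G'}.
\]
\end{prop}

\begin{proof}
More generally, for $M\in\Sp_G$ consider the map
\[
\theta_M:(M\otimes\Sigma^\infty_+Z^S)^G\to L_{G,S}(M):=\lim_{\J(G,S)}(\sigma_*M\otimes N^{S'}E)^{G'}.
\]
By Lemmas \ref{lem:strata} and \ref{lem:orbits}, the target is the limit of a tower in which a figure $x=(H\backslash G,\,S'\to S/H)$ contributes the layer
\begin{equation}\label{eq:layers}
(\Phi^HM\otimes E^{\otimes S'})_{h\Aut(x)}.
\end{equation}
When $M$ is connective, this spectrum is $|S'|$-connective. So $L_{G,S}$ is exact and preserves colimits of connective $G$-spectra.

\emph{Step 1: $G=1$ and $M=\bS$.} Let $L_m$ be the limit over the objects with $|S'|\leq m$, regarded as a functor of an arbitrary spectrum $E$. By \eqref{eq:layers}, the fiber of $L_m\to L_{m-1}$ is $((E^S)^{\otimes m})_{h\Sigma_m}$. Hence $L_m$ is $m$-excisive, with Goodwillie tower $(L_j)_{j\leq m}$.

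The objects with $G'=1$ and $|S'|=m$ form the groupoid of $m$-element sets over $S$. Restriction to them gives maps
\[
\bS[Z^S]\to L_m\to((E^S)^{\otimes m})^{h\Sigma_m}.
\]
The composite is $\gamma_m$ for the spectrum $E^S$. On the top layer of $L_m$, the second map is a sum of maps of the form $N_{h\Gamma}\to N^\Gamma\to N^{h\Gamma}$, so it is the norm. By Lemma \ref{lem:layer}, the first map is an equivalence on $m$-th layers. This holds for all $m$, so $L_m\simeq P_m\bS[Z^S]$. For $1$-connective $E$ the tower converges, and $\theta_\bS$ is an equivalence.

\emph{Step 2: $M=M_H$.} Put $W=W_GH$. Precomposition with the morphism $G\to1$ given by $H\backslash G$ defines a functor $\J(1,S/H)\to\J(G,S)$. Restricting along it, and applying the projection $\Phi^HM\simeq\prod_W\bS\to\bS$, we get a commutative square
\[
\begin{tikzcd}
(M\otimes\Sigma^\infty_+Z^S)^G\arrow[r,"\theta_M"]\arrow[d]&L_{G,S}(M)\arrow[d]\\
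\bS[Z^{S/H}]\arrow[r,"\theta_\bS"]&L_{1,S/H}(\bS).
\end{tikzcd}
\]
The bottom map is an equivalence by Step 1. The left map is an equivalence by \eqref{eq:conc}, since $\Phi^HM$ is coinduced from the trivial group. The right map respects the filtrations by size, up to a constant shift, and we check that it is an equivalence on layers.

Only figures of the form $x=(H\backslash G,\,S'\to S/H)$ contribute to the source. Put $\Gamma=\Aut(x)$, and let $\Gamma_0$ be the kernel of $\Gamma\to W$. The isomorphism classes of figures for $(1,S/H)$ which map to $x$ correspond to the orbits of $\Gamma$ on $W$, and each has automorphism group $\Gamma_0$. At $(\Gamma,x)$, the $\Gamma$-spectrum $\sigma_*M$ is the pullback of $\Coind_1^W\bS$. This is the product, over the same orbits, of copies of $\Coind_{\Gamma_0}^\Gamma\bS$.

The identification of Lemma \ref{lem:orbits} is compatible with restriction to subgroups. So the map on layers is the product, over the orbits, of the maps
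\[
(E\Gamma_+\otimes\Coind_{\Gamma_0}^\Gamma\bS\otimes N^{S'}E)^\Gamma\to(E\Gamma_+\otimes N^{S'}E)^{\Gamma_0}
\]
given by restriction and the counit of coinduction. These are equivalences, and hence so is $\theta_M$.

\emph{Step 3: conclusion.} The connective $M$ for which $\theta_M$ is an equivalence are closed under colimits and extensions. Since induction and coinduction agree, there is a cofiber sequence
\[
\Sigma^\infty_+(G\times_HE\mathcal P_H)\to\Sigma^\infty_+G/H\to M_H.
\]
Its first term is a colimit of spectra $\Sigma^\infty_+G/K$ with $|K|<|H|$. By Step 2 and induction on $|H|$, the map $\theta_M$ is an equivalence for every $M=\Sigma^\infty_+G/H$. The case $H=G$ is the proposition.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Corollary \ref{cor:Lglo} and Theorem \ref{thm:recog}, it remains to prove (F). Let $C\in\cCAlg^{\Glop}$, let $E$ be $1$-connective, and put $Z=\Omega^\infty E$.

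Let $\K_0\subset\K$ be the wide subcategory of coCartesian morphisms. Then $\K_0\simeq\Glop_{*/}$, which has the initial object $(*,*)$. On $\K_0$ we have the functor
\[
g(Y,S)=\Map_{\Sp_Y}(C(Y),N^SE),
\]
and $\epsilon$ induces a map $h_Z|_{\K_0}\to g$. We claim that this exhibits $h_Z$ as the right Kan extension of $g$. Granting the claim, Lemma \ref{lem:formula} gives
\[
\Map(C,\bS[Z])\simeq\lim_\K h_Z\simeq\lim_{\K_0}g\simeq\Map_{\Sp}(UC,E),
\]
and the composite is $f\mapsto\epsilon\circ Uf$. This is (F).

The value of the Kan extension at $(Y,S)$ is the limit of $g(Y',S')$ over the category of pairs $(\sigma:Y\to Y',\ S'\to\sigma_!S)$, with morphisms taken in $\K_0$. We simplify this category in two stages.

First, the pairs with $\sigma$ inert form a coreflective, hence coinitial, subcategory. The coreflection replaces $Y'$ by $\sigma_!(*)\sslash Y'$ and regards $S'$ as an object over $\sigma_!(*)$. Its universal property is \eqref{eq:lift}. Morphisms between such pairs are inert.

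Second, an inert morphism to a connected groupoid factors uniquely through restriction to one component of its source. The functor $g$ is the product of its values on components. So our diagram is right Kan extended from the pairs with $Y'$ connected. These pairs form the disjoint union of the categories $\J(G,S|_{BG})$, as $BG$ ranges over the components of $Y$.

Since $h_Z(Y,S)$ is also a product over components, we may assume $Y=BG$. By \eqref{eq:triv}, the comparison map is then obtained by applying $\Map(UC,-)$ to the equivalence of Proposition \ref{prop:key}.
\end{proof}

\section{Models for finite complexes}\label{sect:finite}

We now return to rings. For a finite complex $X$, the object $\bS^X$ of $\CAlg^\ff$ or $\CAlg^{\Glop}$ is the limit of the constant $X$-indexed diagram at the initial object $\bS$. There is no choice in this lift, since the forgetful functors are conservative and preserve finite limits.

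\subsection{Extended global algebras}

\begin{proof}[Proof of Theorem C for $\CAlg^{\Glop}$]
The functors $\sigma_*$ are symmetric monoidal, so duality identifies the dualizable objects of $\Sp_\bullet$ with those of $\Sp_\bullet^\op$, naturally on $\Glop$. This gives an anti-equivalence between the extended global algebras and the extended global coalgebras whose underlying spectra are finite. It takes $\bS^X$ to $\bS[X]$. Part (1) follows from Theorem B. In fact, $\Map(\bS^X,\bS^Y)\simeq\Map(Y,\Z_\infty X)$ for all finite $X$ and $Y$ with $X$ connected.

The conditions in (2) are clearly necessary. If they hold, the fiber of the counit of the dual coalgebra $C$ is a finite spectrum with no mod $p$ homology below degree $2$, for every $p$. So $C$ is simply connected, and Theorem B gives $C\simeq\bS[X]$ with $X$ simply connected. The total homology of $X$ is finitely generated, so $X$ is equivalent to a finite complex.
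\end{proof}

\subsection{Frobenius fixed rings}

We do not assume that the action of Theorem \ref{thm:nik} is dual to Yuan's action on finite objects. Instead, we compare the two through their models for $p$-complete spaces. Write $\CAlg_p^\ff$ for the homotopy fixed points of Yuan's action at $p$.

\begin{proof}[Proof of Theorem C for $\CAlg^\ff$]
(1) Let $X$ be a nilpotent finite complex. It suffices to show that $X\to\Map_{\CAlg^\ff}(\bS^X,\bS)$ is an equivalence. Put
\[
M_p=\Map_{\CAlg}(\bS_p^X,\bS_p),\qquad
F_p=\Map_{\CAlg_p^\ff}(\bS_p^X,\bS_p),\qquad
F'_p=\Map_{\cCAlg_p^\ff}(\bS_p,\bS_p[X]).
\]
By duality, the spaces $\Map_{\CAlg^\ff}(\bS^X,\bS)$ and $\Map_{\cCAlg^\ff}(\bS,\bS[X])$ are the pullbacks of the same map $\Map_{\CAlg}(\bS^X,\bS)\to\prod_pM_p$ to $\prod_pF_p$ and to $\prod_pF'_p$.

By \cite[\S7.1]{Yuan}, $F_p$ is the space of $\E_\infty$-maps from $\bS^X$ to the spherical Witt vectors of $\overline\F_p$. By \cite[Corollary 0.5]{BS}, this space is the $p$-completion of $X$. So $X\to F_p$ is an $\F_p$-homology localization, and so is $X\to F'_p$ by Corollary \ref{cor:padic}.

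The space $M_p$ is $\F_p$-local, being a limit of spaces of maps into $p$-complete spectra. Hence $F_p\simeq F'_p$ under $X$ and over $M_p$. The two pullbacks therefore agree under $X$, and Theorem A applies.

(2) Let $A$ satisfy the conditions. By \cite[Theorem B]{Yuan}, for each $p$ there is an equivalence $A^\wedge_p\simeq\bS_p^{X_p}$ in $\CAlg_p^\ff$, where $X_p$ is a simply connected $p$-complete space with finite total mod $p$ homology. Let $C$ be the coalgebra dual to $A$. As above, it is simply connected. The dual equivalences $C^\wedge_p\simeq\bS_p[X_p]$ lift $C$ to $\cCAlg^\ff$.

By Theorem A, there is an equivalence $e:\bS[X]\simeq C$ in $\cCAlg^\ff$ with $X$ simply connected, and again $X$ is a finite complex. By Corollary \ref{cor:padic}, the map $e^\wedge_p:\bS_p[X]\to\bS_p[X_p]$ is induced by a map of spaces $u_p:X\to X_p$. So the dual of $e$ is an equivalence of $\E_\infty$-rings $A\simeq\bS^X$ whose $p$-completion is
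\[
A^\wedge_p\simeq\bS_p^{X_p}\xrightarrow{u_p^*}\bS_p^X.
\]
The map $u_p^*$ lifts to $\CAlg_p^\ff$, because its target is a limit over $X$ and evaluation at the points of $X_p$ lifts functorially. Thus $A\simeq\bS^X$ in $\CAlg^\ff$.
\end{proof}

\subsection{Further extensions and questions}

Cofreeness also describes the objects which are connected but not simply connected. Call a map $\bS\to C$ a \emph{pointed connected} coalgebra if $\overline C=\cofib(\bS\to UC)$ is $1$-connective.

\begin{cor}
In either model, $C\mapsto\overline C$ identifies the $\infty$-category of pointed connected coalgebras with the $\infty$-category of coalgebras over the comonad $\Sigma^\infty\Omega^\infty$ on $1$-connective spectra. In particular, the two models have equivalent $\infty$-categories of pointed connected objects.
\end{cor}

\begin{proof}
The functor $C\mapsto\overline C$ is conservative. By (F), it has the right adjoint $E\mapsto\bS[\Omega^\infty E]$. The factorization of $\Sigma^\infty$ through $\bS[-]$ identifies the resulting comonad with $\Sigma^\infty\Omega^\infty$.

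The counit splits $UC\simeq\bS\oplus\overline C$ naturally. So, by the Barr--Beck--Lurie theorem \cite[\S4.7.3]{HA}, it remains to see that a $U$-split cosimplicial coalgebra has a limit which is preserved by $U$.

Split totalizations are preserved by every functor. In the first model, they are preserved by tensor powers and by $p$-completion. The limit formed in $\Lax(\Sp)$ is therefore a coalgebra, and its $p$-completions are the limits in $\cCAlg_p$. These are perfect and inherit fixed point structures. In the second model, the totalization is split in each $\Sp_Y$ and is preserved by each $\sigma_*$, so the limit can be formed pointwise.
\end{proof}

We do not determine which of these coalgebras are suspension spectra.

\begin{qst}
Is there an intrinsic characterization of the coalgebras $\bS[X]$ with $X$ nilpotent, or with $X$ merely connected?
\end{qst}

\begin{thebibliography}{99}

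\bibitem{AK} S. Ahearn and N. Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. 2 (2002), 591--647.

\bibitem{Antieau} B. Antieau, \emph{Spherical Witt vectors and integral models for spaces}, arXiv:2308.07288.

\bibitem{BB} T. Bachmann and R. Burklund, \emph{$\E_\infty$-coalgebras and $p$-adic homotopy theory}, arXiv:2402.15850.

\bibitem{BH} J. Blomquist and J. Harper, \emph{Higher stabilization and higher Freudenthal suspension}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BS} R. Burklund and V. Subramanian, \emph{Fixed points via tilting}, arXiv:2611.01985.

\bibitem{EM} S. Eilenberg and J. C. Moore, \emph{Homology and fibrations I}, Comment. Math. Helv. 40 (1966), 199--236.

\bibitem{GHN} D. Gepner, R. Haugseng and T. Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. 22 (2017), 1225--1266.

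\bibitem{Glasman} S. Glasman, \emph{Goodwillie calculus and Mackey functors}, arXiv:1610.03127.

\bibitem{Goodwillie} T. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

\bibitem{Heuts} G. Heuts, \emph{Goodwillie approximations to higher categories}, Mem. Amer. Math. Soc. 272 (2021); arXiv:1510.03304.

\bibitem{Horel} G. Horel, \emph{Binomial rings and homotopy theory}, J. Reine Angew. Math. 813 (2024).

\bibitem{Klein} J. Klein, \emph{Moduli of suspension spectra}, Trans. Amer. Math. Soc. 357 (2005), 489--507.

\bibitem{KSZ} D. Kubrak, G. Shuklin and A. Zakharov, \emph{Derived binomial rings I: integral Betti cohomology of log schemes}, preprint, 2023.

\bibitem{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Mandell} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001), 43--94.

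\bibitem{MandellZ} M. Mandell, \emph{Cochains and homotopy type}, Publ. Math. IH\'ES 103 (2006), 213--246.

\bibitem{Nik} T. Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem{Quillen} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969), 205--295.

\bibitem{Riedel} F. Riedel, \emph{On the deformation theory of $\E_\infty$-coalgebras}, arXiv:2303.12958.

\bibitem{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.

\bibitem{Yuan} A. Yuan, \emph{Integral models for spaces via the higher Frobenius}, J. Amer. Math. Soc. 36 (2023), 107--175; arXiv:1910.00999.

\end{thebibliography}

\end{document}
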